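\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{notat}{Notation and conventions}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\m}{\mathbf m}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\bb}{\mathbf b}
\newcommand{\kk}{\mathbf k}
\newcommand{\uu}{\mathbf u}
\newcommand{\A}{\mathbf A}
\newcommand{\0}{\mathbf 0}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\bmod}[1]{\,(\mathrm{mod}\ #1)}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
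\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Singular intersections of quadrics in eight variables]{A power saving for singular intersections\\ of quadrics in eight variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Browning and Munshi counted rational points, with a power-saving error term, on intersections of two quadrics in at least nine variables having two singular points conjugate over $\QQ(i)$. We obtain a power saving in eight variables, where square-root cancellation no longer suffices. We also show that one senary quadratic form, evaluated at the zeros of another, has a level of distribution beyond the square root of its size.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two quadratic forms in $m$ variables are expected to have about $B^{m-4}$ common integer zeros of size $B$. Square-root cancellation in the circle method produces an error of size $B^{m/2}$. The two quantities meet at $m=8$, and this paper is about saving a power of $B$ there.

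Let $Q_1,Q_2\in\ZZ[x_1,\dots,x_n]$ be quadratic forms. We suppose throughout that $Q_2$ is non-singular and that $Q_1=Q_2=0$ defines a non-singular complete intersection $V\subset\PP^{n-1}$. The equations
$$
Q_1(\x)=x_{n+1}^2+x_{n+2}^2,\qquad Q_2(\x)=0
$$
then define a variety $X\subset\PP^{n+1}$ whose only singularities are two points conjugate over $\QQ(i)$. The existence of rational points on such varieties is understood through work of Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CT}. Their density is measured by
$$
S(B)=\sum_{\substack{\x\in\ZZ^n,\ 2\nmid Q_1(\x)\\ Q_2(\x)=0}}r(Q_1(\x))\,W\Big(\frac{\x}{B}\Big),
$$
where $r$ counts representations as a sum of two squares and $W:\RR^n\to\RR_{\geq0}$ is smooth and compactly supported.

An asymptotic formula follows from Birch \cite{birch} for $n\geq12$, and from Cook \cite{cook} for suitable diagonal forms with $n\geq7$. Browning and Munshi \cite[Theorem 1]{BM} proved that $S(B)=cB^{n-2}+O(B^{n-2-\delta})$ for all $n\geq7$, and singled out $n=6$ as the case their argument just misses. In \cite{BM2} they obtained a power saving for a special diagonal family with $n=6$, in which both forms are built from sums of two squares and $V$ is singular. Arala \cite{arala} has replaced $x_{n+1}^2+x_{n+2}^2$ by more general binary forms when $n\geq8$. For non-singular intersections of two quadrics, power savings are due to Munshi \cite{munshi} for $m\geq11$, to Li, Rydin Myerson and Vishe \cite{LRV} for $m\geq10$, and to Kim and Yeon \cite{KY} for $m\geq9$. Our main result treats $n=6$, that is $m=8$, with no further condition on the forms.

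\begin{theorem}\label{th1}
Let $n=6$, let $V$ and $Q_2$ be non-singular, and suppose that $Q_1>0$ on $\supp(W)$. Then
$$
S(B)=cB^4+O(B^{4-\delta})
$$
with $\delta=10^{-6}$. Here $c=\sigma_\infty\prod_p\sigma_p$ is the product of local densities defined in \cite[\S8]{BM}.
\end{theorem}

Thus \cite[Theorem 1]{BM} holds for every $n\geq6$. The condition $\nabla Q_1\gg1$ imposed there follows from ours by Euler's identity. We have not tried to optimise $\delta$.

Let $\chi$ be the non-principal character modulo $4$. Since $r=4(1*\chi)$, the problem is to count zeros of $Q_2$ with $d\mid Q_1(\x)$, for $d$ up to about $B$. Our argument does not use the oscillation of $\chi(d)$, and it goes a little past this range.

\begin{theorem}\label{th2}
Under the hypotheses of Theorem \ref{th1}, and with the same $\delta$, we have
$$
\sum_{\substack{d\leq B^{1+\delta}\\ 2\nmid d}}\Bigg|\sum_{\substack{\x\in\ZZ^6,\ Q_2(\x)=0\\ Q_1(\x)\equiv1\bmod 4,\ d\mid Q_1(\x)}}W\Big(\frac{\x}{B}\Big)-\tau_\infty\mathfrak S(d)B^4\Bigg|\ll B^{4-\delta}.
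$$
Here $\tau_\infty=\lim_{\epsilon\to0}(2\epsilon)^{-1}\int_{|Q_2(\y)|\leq\epsilon}W(\y)\dd\y$, and $\mathfrak S(d)$ is the singular series \eqref{eq:series}.
\end{theorem}

We start as in \cite{BM}, detecting $Q_2(\x)=0$ by Heath-Brown's form of the circle method \cite{H} and applying Poisson summation. We quote from \cite{BM} the evaluation of the zero frequency. For moduli $d$ of size $D$, the non-zero frequencies $\m\in\ZZ^6$ contribute at most about $B^2D^2+B^3D$. Both terms are as large as the main term when $D=B$, and they need different remedies.

The first term comes from generic $\m$. The exponential sum modulo $d$ is then essentially a coefficient of a quadratic Hecke $L$-function over a quintic field depending on $\m$. The conductor is too large for the convexity bound to give cancellation in a sum of length $D$. We show instead that there is cancellation for almost all $\m$, by raising the sum to a high power and applying duality. This is Linnik's device, in the form used by Duke and Kowalski \cite{DK}. It works unconditionally here because the convolution of two of our $L$-functions is again a Hecke $L$-function, which is usually entire by Hilbert's irreducibility theorem.

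The use of $L$-functions of hyperplane sections in the circle method goes back to conditional work of Hooley \cite{hooley} on cubic forms, and Wang \cite{wang} showed that a large sieve hypothesis can replace the Riemann hypothesis there. Dirichlet $L$-functions play this part in \cite{BM2}. We also mention the power saving of Leung and Pandey \cite{LP} for the related divisor sum over values of $x^4+y^4$. Zero-free half-planes for Hecke $L$-functions have recently been announced (see \cite{liu}), but we do not use them.

The second term comes from $\m$ on the quadric dual to $Q_2=0$. It corresponds to the secondary term found by Getz \cite{getz} for a single quadratic form. We do not estimate it directly. Up to a small error it is $B^3$ times a quantity independent of $B$, so it can be read off from the same problem in a slightly smaller box, where the trivial bound is good enough.

One would like a power saving for $n=5$ as well, and we do not achieve this. There the hyperplane sections of $V$ are curves of genus one, and the sum over $d$ would have to yield a saving of more than $D^{1/4}$, far beyond what our argument gives.

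\begin{notat}
From now on $n=6$. Implied constants may depend on $Q_1,Q_2,W$, on a small number $\ve>0$ and on a large number $A$, both of which may change from line to line. We put $|\x|=\max|x_i|$ and $e_q(x)=e(x/q)=\exp(2\pi ix/q)$. A star on a sum restricts it to units, and $d\sim D$ means $D/2<d\leq D$. We write $d\mid N^\infty$ if $d$ divides a power of $N$, and $(d,N^\infty)$ for the largest divisor of $d$ with this property. We often use the bound
\begin{equation}\label{eq:rankin}
\#\{d\leq x:d\mid N^\infty\}\ll(x|N|)^\ve\qquad(N\neq0).
\end{equation}
For non-zero $\m\in\ZZ^6$ we let $g(\m)$ be the greatest common divisor of its coordinates. Finally we fix
$$
\eta=10^{-4}=100\delta,\qquad \theta=5\eta=\tfrac1{2000}.
$$
\end{notat}

\section{Auxiliary estimates}

\subsection{The pencil of quadrics}

Let $\A_i$ be the Hessian matrix of $Q_i$, so that $Q_i(\x)=\frac12\x^T\A_i\x$. For $\bb=(b_1,b_2)$ put
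$$
\A(\bb)=b_1\A_1+b_2\A_2,\qquad f(\bb)=\det\A(\bb),\qquad F_\m(\bb)=\m^T\adj(\A(\bb))\,\m.
$$
Thus $f$ is a binary sextic and $F_\m$ is a binary quintic. Define quadratic forms $Q^*$ and $Q^\dagger$ by
$$
F_\m(u,1)=Q^*(\m)+Q^\dagger(\m)u+\cdots.
$$
Then $Q^*$ is the non-singular form dual to $Q_2$.

We take the following from \cite[\S2.2]{BM}. The form $f$ has distinct roots. The dual variety of $V$ is defined by an irreducible integral form $G$ of degree $16$. We write $\Delta$ for the even square-free integer called $\Delta_V$ there. If $p\nmid\Delta$ then $\A_2$ is invertible modulo $p$ and $f$ has distinct roots modulo $p$.

\begin{lemma}\label{lem:roots}
Let $p\nmid\Delta$. Then $\A(\bb)$ has rank at least $5$ modulo $p$ whenever $p\nmid\bb$. Suppose that $p^v\,\|\,g(\m)$, and let $\nu_j$ be the number of $[\bb]\in\PP^1(\ZZ/p^j\ZZ)$ with $p^j\mid F_\m(\bb)$. Then $\nu_j\ll p^{(4j+2v)/5}$, and $\nu_1\leq5$ if $v=0$.
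\end{lemma}

\begin{proof}
Over $\overline{\FF}_p$ we may change coordinates so that $\A(\bb)=\diag(L_1(\bb),\dots,L_6(\bb))$, with pairwise non-proportional linear forms $L_i$. This gives the first assertion. In these coordinates $F_\m$ is a non-zero multiple of $\sum_im_i^2\prod_{k\neq i}L_k$, which vanishes identically only for $\m=\0$. Hence $p^{-2v}F_\m$ is integral and non-zero modulo $p$.

A polynomial of degree at most $5$ which is non-zero modulo $p$ has $O(p^{4k/5})$ roots modulo $p^k$ (see \cite{kon}). So $\nu_j\ll p^{2v+4(j-2v)/5}$ if $j>2v$. For $j\leq2v$ the trivial bound suffices.
\end{proof}

\subsection{Counting frequencies}

\begin{lemma}\label{lem:count}
Let $M\geq1$. The number of $\m\in\ZZ^6$ with $|\m|\leq M$ is
\begin{enumerate}
\item $O(M^{4+\ve})$ subject to $Q^*(\m)=t$, uniformly in $t$, and likewise subject to $Q_2(\m)=0$;
\item $O(M^{4+\ve})$ subject to $G(\m)=0$;
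\item $O(M^{13/4+\ve})$ subject to $Q^*(\m)=Q^\dagger(\m)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two parts are \cite[Lemma 3]{BM} and \cite[(7.1)]{BM}. For the third we expand
$$
F_\m(u,1)=f(u,1)\big(\m^T\A_2^{-1}\m-u\,\m^T\A_2^{-1}\A_1\A_2^{-1}\m+\cdots\big).
$$
The two equations therefore say that $\adj(\A_2)\m$ lies on the affine cone over $V$, which is irreducible of dimension $4$ and degree $4$. By Pila \cite{pila}, an irreducible affine variety of dimension $k$ and degree $l$ has $O(M^{k-1+1/l+\ve})$ integer points of size $O(M)$.
\end{proof}

These bounds will be used with the weight
$$
\omega(\m)=|\m|^{-2}\big(1+|\m|/\sqrt D\big)^{-A}.
$$
Suppose that a cone $\mathcal C$ has $O(M^{k+\ve})$ integer points of size at most $M$, where $3<k\leq6$. Summing over $g=g(\m)$, we find that
\begin{equation}\label{eq:cone0}
\sum_{\substack{\m\in\mathcal C\\0<|\m|\leq M}}\frac{g(\m)^2}{|\m|^2}\ll\sum_{g\leq M}(M/g)^{k-2+\ve}\ll M^{k-2+\ve}.
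\end{equation}
A dyadic decomposition then gives
\begin{equation}\label{eq:cone}
\sum_{\0\neq\m\in\mathcal C}g(\m)^2|\m|^\ve\omega(\m)\ll D^{k/2-1+\ve}.
\end{equation}

\subsection{A family of number fields}

Put
$$
H(\m)=F_\m(1,0)\,\disc(F_\m)\,\Res(F_\m,f).
$$
To a pair $\m,\m'\in\ZZ^6$ we attach the algebras
$$
K=\QQ[u,u']/\big(F_\m(u,1),F_{\m'}(u',1)\big),\qquad L=K[y]/\big(y^2-f(u,1)f(u',1)\big).
$$
If $H(\m)H(\m')\neq0$ they have dimensions $25$ and $50$. We call the pair \emph{good} if, in addition, $L$ is a field.

\begin{lemma}\label{lem:hilbert}
The polynomial $H$ is non-zero. All but $O(M^{23/2+\ve})$ pairs with $|\m|,|\m'|\leq M$ are good.
\end{lemma}

\begin{proof}
As in Lemma \ref{lem:roots}, we have $\adj\A(\bb)\neq0$ for every non-zero $\bb\in\mathbb C^2$. So neither $F_\m(1,0)$ nor $\Res(F_\m,f)$ vanishes identically. Regard $\m,\m'$ as indeterminates, and let $\mathcal L$ be the algebra over $\QQ(\m,\m')$ defined in the same way as $L$. It has dimension $50$, and $y$ is a unit in it.

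Since $f(u,1)$ is square-free and non-constant, the ring
$$
\mathcal O=\QQ[u,u',y,y^{-1}]/\big(y^2-f(u,1)f(u',1)\big)
$$
is a domain. At every point of its spectrum, $F_\m(u,1)$ and $F_{\m'}(u',1)$ are quadratic forms of rank $6$ in $\m$ and $\m'$ respectively. Hence $\mathcal O[\m,\m']/(F_\m(u,1),F_{\m'}(u',1))$ is flat over $\mathcal O$ with geometrically integral fibres, and so is a domain. As $\mathcal L$ is a localisation of this ring, it is a field. In particular $\disc(F_\m)$ does not vanish identically.

It follows that the pairs which are not good lie in a thin subset of $\ZZ^{12}$. By Cohen's theorem \cite{cohen} (see also \cite[Chapter 13]{serre}), such a set has $O(M^{12-1/2}\log 2M)$ elements of size at most $M$.
\end{proof}

\section{Preliminary transformation of $S(B)$}

Call a family of weights $W_d(\y)$ \emph{admissible} if it is smooth in $\y$ and in the real variable $d>0$, is supported on $\y\in\supp(W)$, and satisfies $(d\,\partial_d)^i\partial_\y^{\boldsymbol\beta}W_d(\y)\ll_{i,\boldsymbol\beta}1$ for all $i$ and $\boldsymbol\beta$. Given such a family, an odd integer $d$ and $P\geq2$, we set
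$$
N_d(P)=\sum_{\substack{\x\in\ZZ^6,\ Q_2(\x)=0\\ Q_1(\x)\equiv1\bmod4,\ d\mid Q_1(\x)}}W_d\Big(\frac{\x}{P}\Big).
$$
Let $h(r,z)$ be the function in Heath-Brown's expansion of the $\delta$-symbol \cite[Theorem 1]{H}. Define
\begin{align*}
T_{d,q}(\m)&=\sideset{}{^*}\sum_{a\bmod q}\ \sum_{\substack{\kk\bmod{4dq},\ Q_1(\kk)\equiv1\bmod4\\ d\mid Q_1(\kk),\ d\mid Q_2(\kk)}}e_{4dq}\big(4aQ_2(\kk)+\m.\kk\big),\\
I_{d,q}(\m;P)&=\int_{\RR^6}h\Big(\frac{q\sqrt d}{P},Q_2(\y)\Big)W_d(\y)\,e\Big(-\frac{P\m.\y}{4dq}\Big)\dd\y.
\end{align*}
The integral makes sense for all real $d,q>0$, and vanishes unless $q\sqrt d\ll P$.

\begin{lemma}\label{lem:delta}
For odd $d\leq P^{3/2}$ we have
$$
N_d(P)=\frac{P^4}{4^6d^5}\sum_{\m\in\ZZ^6}\sum_{q=1}^\infty\frac{T_{d,q}(\m)I_{d,q}(\m;P)}{q^6}+O(P^{-A}).
$$
\end{lemma}

\begin{proof}
This is the calculation of \cite[Lemma 8]{BM}. We detect the vanishing of the integer $Q_2(\x)/d$ using \cite[Theorem 1]{H} with parameter $P/\sqrt d\geq P^{1/4}$, and apply Poisson summation to $\x$ modulo $4dq$.
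\end{proof}

Write $Z_d(P)$ for the contribution of $\m=\0$, write $U_d(P)$ for that of the $\m$ with $Q^*(\m)\neq0$, and write $Y_d(P)$ for that of the $\m\neq\0$ with $Q^*(\m)=0$. Then
\begin{equation}\label{eq:split}
N_d(P)-Z_d(P)=U_d(P)+Y_d(P)+O(P^{-A}).
\end{equation}
By \cite[(8.6)]{BM} we have
\begin{equation}\label{eq:T0}
T_{d,q}(\0)\ll d^{4+\ve}q^4.
\end{equation}
The singular series in Theorem \ref{th2} is
\begin{equation}\label{eq:series}
\mathfrak S(d)=\frac1{4^6d^5}\sum_{q=1}^\infty\frac{T_{d,q}(\0)}{q^6}\ll d^{-1+\ve}.
\end{equation}

Let $1\leq\Xi\leq B/\Delta$ be a parameter. We use $\sum^\sharp$ for a sum over odd $d$ with $(d,\Delta^\infty)\leq\Xi$, and $\sum^\flat$ for a sum over the remaining odd $d$. The next statement is \cite[Lemmas 5 and 30]{BM}, which hold for all $n\geq5$. The weights are those defined in \cite[(3.1)]{BM}.

\begin{lemma}\label{lem:main}
There are $O(\log B)$ admissible families, indexed by $T$ and vanishing unless $d\ll B$, for which the corresponding quantities $N_d^{(T)}$ and $Z_d^{(T)}$ satisfy
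$$
S(B)=4\sum_T\sum_{2\nmid d}\chi(d)N^{(T)}_d(B)
$$
and
$$
4\sum_T\sideset{}{^\sharp}\sum_d\chi(d)Z_d^{(T)}(B)=cB^4+O\big(\Xi^{-1}B^{4+\ve}+B^{7/2+\ve}\big).
$$
\end{lemma}

The moduli in $\sum^\flat$ are removed as in \cite[Lemma 6]{BM}.

\begin{lemma}\label{lem:flat}
For any admissible family, $\sum^\flat_d|N_d(B)|\ll\Xi^{-1/6}B^{4+\ve}+\Xi B^{3+\ve}$.
\end{lemma}

\begin{proof}
Each $d$ in the sum has a divisor $k\mid\Delta^\infty$ with $\Xi<k\leq\Delta\Xi$, and there are $O(B^\ve)$ such $k$. Each $\x$ is counted for $O(B^\ve)$ values of $d$. Finally, \cite[Lemma 4]{BM} states that $Q_2$ has $O(k^{-1/6}B^{4+\ve}+kB^{3+\ve})$ zeros $\x\ll B$ with $k\mid Q_1(\x)$.
\end{proof}

We need the estimates of \cite[Lemmas 11 and 12]{BM} in a slightly wider range, so we include a proof.

\begin{lemma}\label{lem:I}
We have $I_{d,q}(\0;P)\ll1$. For $\m\neq\0$, each of $I_{d,q}(\m;P)$, $d\,\partial_dI_{d,q}(\m;P)$ and $q\,\partial_qI_{d,q}(\m;P)$ is
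$$
\ll\Big(\frac{dq}{P|\m|}\Big)^2\Big(1+\frac{|\m|}{\sqrt d}\Big)^{-A}.
$$
\end{lemma}

\begin{proof}
Consider functions $k(r,z)$ satisfying
$$
\partial_r^i\partial_z^jk(r,z)\ll_{i,j,A}r^{-1-i-j}(1+|z|/r)^{-A}\qquad(0<r\ll1,\ z\ll1).
$$
This class contains $h$, by \cite[Lemma 5]{H}, and is preserved by $r\partial_r$ and $z\partial_z$. For such $k$, and for $w$ supported in $\supp(W)$ with bounded derivatives, put
$$
J(k,w)=\int k(r,Q_2(\y))w(\y)e(-\uu.\y)\dd\y.
$$
After inserting a fixed cut-off in $z$ we may write $k(r,z)=\int\hat k(t)e(tz)\dd t$, where $\hat k(t)\ll(1+r|t|)^{-A}$. Since $Q_2$ is non-singular, we have
$$
\int w(\y)e(tQ_2(\y)-\uu.\y)\dd\y\ll(1+|t|)^{-3}.
$$
As $|\nabla Q_2|\asymp1$ on $\supp(W)$, integration by parts improves this to $O((1+|t|+|\uu|)^{-A})$ unless $|t|\asymp|\uu|$. Hence
$$
J(k,w)\ll(1+|\uu|)^{-2}(1+r|\uu|)^{-A}.
$$
The choice $r=q\sqrt d/P$ and $\uu=P\m/(4dq)$ gives the bounds for $I_{d,q}$.

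The operators $d\,\partial_d$ and $q\,\partial_q$ act as linear combinations of $r\partial_r$, of $\uu.\nabla_\uu$, and of $d\,\partial_d$ applied to $W_d$. Integration by parts gives
$$
\uu.\nabla_\uu J(k,w)=-J(k,6w+\y.\nabla w)-2J(z\partial_zk,w),
$$
so the derivatives obey the same bound.
\end{proof}

\section{Analysis of $S_{d,q}(\m)$}

For odd $d$ and $q$ let
$$
S_{d,q}(\m)=\sideset{}{^*}\sum_{a\bmod q}\ \sum_{\substack{\kk\bmod{dq}\\ d\mid Q_1(\kk),\ d\mid Q_2(\kk)}}e_{dq}\big(aQ_2(\kk)+\m.\kk\big).
$$
By \cite[Lemma 10]{BM} we have $S_{d_1d_2,q_1q_2}=S_{d_1,q_1}S_{d_2,q_2}$ if $(d_1q_1,d_2q_2)=1$. The condition $Q_1(\kk)\equiv1\bmod4$ is unchanged when $\kk$ is multiplied by an odd number. Therefore \cite[Lemma 9 and (3.4)]{BM} give, for odd $q$,
\begin{equation}\label{eq:two}
T_{d,2^\ell q}(\m)=T_{1,2^\ell}(\m)S_{d,q}(\m),\qquad T_{1,2^\ell}(\m)\ll2^{4\ell}.
\end{equation}
Let $c_q$ be the Ramanujan sum and let $\psi(q)=(\frac{-\det\A_2}{q})$. By \cite[Lemma 15]{BM},
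\begin{equation}\label{eq:d=1}
S_{1,q}(\m)=\psi(q)q^3c_q(Q^*(\m))\qquad\text{if }(q,\Delta)=1.
\end{equation}

For general $d$, the estimates in \cite{BM} carry a factor $d^3$, and we need a smaller exponent. Throughout this section $\m\neq\0$ and $p^v\,\|\,g(\m)$. We work with the Gauss sums
$$
\mathcal G_s(\bb;\m)=\sum_{\kk\bmod{p^s}}e_{p^s}\big(b_1Q_1(\kk)+b_2Q_2(\kk)+\m.\kk\big).
$$
If $p\nmid2f(\bb)$, then completing the square shows that
\begin{equation}\label{eq:gauss}
\sideset{}{^*}\sum_{a\bmod{p^s}}\mathcal G_s(a\bb;\m)=\Big(\frac{-f(\bb)}p\Big)^sp^{3s}c_{p^s}(F_\m(\bb)).
\end{equation}

\begin{lemma}\label{lem:mixed}
If $p\mid\Delta$ is odd, then $S_{p^r,p^\ell}(\m)\ll p^{6r+4\ell}$ for all $r,\ell\geq0$.

If $p\nmid\Delta$ and $r,\ell\geq1$, then $S_{p^r,p^\ell}(\m)=0$ unless $p^\ell\mid Q^*(\m)$ and $p\mid Q^\dagger(\m)$. In all cases with $p\nmid\Delta$ and $r,\ell\geq1$ we have
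$$
S_{p^r,p^\ell}(\m)\ll p^{2r+4\ell}\min\big\{p^r,\ p^{(4r+4\ell+2v)/5}\big\},
$$
and the minimum may be replaced by $1$ if $p^2\nmid Q^*(\m)$.
\end{lemma}

\begin{proof}
The first bound is trivial for $\ell=0$. Let $\ell\geq1$ and $s=r+\ell$. Detecting the two congruences by additive characters, we find that
$$
S_{p^r,p^\ell}(\m)=p^{-2r}\sum_{\substack{u\bmod{p^s}\\p^\ell\mid u}}\ \sideset{}{^*}\sum_{a\bmod{p^s}}\mathcal G_s\big(a(u,1);\m\big).
$$
The kernel of $\A(u,1)$ modulo $p^s$ reduces into the kernel of $\A_2$ modulo $p^\ell$, so it has $O(p^{6r})$ elements. Each Gauss sum is therefore $O(p^{3s+3r})$, and the first bound follows.

Now let $p\nmid\Delta$. For $j\geq\ell$ let $n_j$ count the $u$ modulo $p^j$ with $p^\ell\mid u$ and $p^j\mid F_\m(u,1)$. Since $f(u,1)\equiv\det\A_2\bmod p$, it follows from \eqref{eq:gauss} that
$$
S_{p^r,p^\ell}(\m)=\psi(p)^sp^{2r+4\ell}(n_s-n_{s-1}).
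$$
If $p^\ell\nmid Q^*(\m)$ then every $n_j$ is zero. If $p\nmid Q^\dagger(\m)$ then $n_j=n_\ell$ for all $j$, by Hensel's lemma. The general bound follows from $n_j\leq\min\{p^{j-\ell},\nu_j\}$ and Lemma \ref{lem:roots}. Finally, suppose that $p\,\|\,Q^*(\m)$ and $p\mid Q^\dagger(\m)$. Then $p^2\nmid F_\m(u,1)$ whenever $p\mid u$, so that $n_j\leq1$ for all $j$.
\end{proof}

\begin{lemma}\label{lem:pure}
Let $p\nmid\Delta$ and $r\geq1$. Then
$$
S_{p^r,1}(\m)\ll(r+1)^2p^{(29r+11v)/10},
$$
and $S_{p,1}(\m)\ll p^{5/2}$ if $v=0$. If $p\nmid H(\m)$, then $S_{p^r,p^\ell}(\m)=0$ unless $(r,\ell)=(1,0)$, and
$$
S_{p,1}(\m)=p^2\sum_{\substack{u\bmod p\\ p\mid F_\m(u,1)}}\Big(\frac{-f(u,1)}p\Big)+O(p^{3/2}).
$$
\end{lemma}

\begin{proof}
We have $S_{p^r,1}(\m)=p^{-2r}\sum_{\bb\bmod{p^r}}\mathcal G_r(\bb;\m)$. Extracting the power of $p$ that divides $\bb$ gives
\begin{equation}\label{eq:extract}
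S_{p^r,1}(\m)=\sum_{0\leq i\leq\min\{r,v\}}p^{4i}\mathcal D_{r-i}(p^{-i}\m).
\end{equation}
Here $\mathcal D_0=1$ and, for $s\geq1$,
$$
\mathcal D_s(\m)=p^{-2s}\sum_{[\bb]\in\PP^1(\ZZ/p^s\ZZ)}\ \sideset{}{^*}\sum_{a\bmod{p^s}}\mathcal G_s(a\bb;\m).
$$
We sort the points $[\bb]$ according to $j=\min\{s,v_p(f(\bb))\}$. By \eqref{eq:gauss}, those with $j=0$ contribute
\begin{equation}\label{eq:j=0}
p^s\sum_{[\bb]:\ p\nmid f(\bb)}\Big(\frac{-f(\bb)}p\Big)^sc_{p^s}(F_\m(\bb))\ll p^{2s}(\nu_s+\nu_{s-1}),
\end{equation}
where $\nu_0=1$.

For $j\geq1$ there are at most $6p^{s-j}$ points $[\bb]$. For each of them we change coordinates over $\ZZ_p$ so that $\A(\bb)=\diag(\alpha_1,\dots,\alpha_6)$, where $\alpha_1,\dots,\alpha_5$ are units by Lemma \ref{lem:roots}. Then $\mathcal G_s(a\bb;\m)$ vanishes unless $p^j\mid m_6$, in which case it has modulus $p^{3s+j/2}$.

We claim that the sum over $a$ vanishes unless $p^s\mid F_\m(\bb)$. If $j=s$, then $p^s$ divides both $\alpha_6$ and $m_6$, and hence divides $F_\m(\bb)$. If $j<s$, the Gauss sum depends on $a$ only through the factor
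$$
\Big(\frac ap\Big)^je_{p^s}(-\bar a\kappa),\qquad\text{where }\kappa=\sum_i\frac{m_i^2}{2\alpha_i}=\frac{F_\m(\bb)}{2f(\bb)}\in\ZZ_p.
$$
The sum over $a$ is then zero unless $p^{s-1}\mid\kappa$, and the claim follows because $p\mid f(\bb)$. So a given $j\geq1$ contributes
$$
\ll p^{2s+j/2}\min\{p^{s-j},\nu_s\}\leq p^{5s/2}\nu_s^{1/2}.
$$
By Lemma \ref{lem:roots} we obtain $\mathcal D_s(\m)\ll(s+1)p^{29s/10+2v/5}$, and $\mathcal D_1(\m)\ll p^{5/2}$ if $v=0$. Together with \eqref{eq:extract} this proves the first two bounds.

Suppose now that $p\nmid H(\m)$, so that $v=0$. The roots of $F_\m$ modulo $p$ are simple, and so $p$ cannot divide both $Q^*(\m)$ and $Q^\dagger(\m)$. Thus Lemma \ref{lem:mixed} disposes of $\ell\geq1$. Moreover, no root is $[1,0]$ or a root of $f$. By the claim, only $j=0$ contributes to $\mathcal D_r(\m)$. For $r\geq2$, Hensel's lemma shows that the sum in \eqref{eq:j=0} vanishes on each residue class modulo $p$. For $r=1$ it equals the stated main term minus $p\sum_{[\bb]}(\frac{-f(\bb)}p)$, and the latter is $O(p^{3/2})$ by Weil's bound.
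\end{proof}

We now assemble the local estimates. Let $w$ be the multiplicative function with $w(p^\ell)=p^{4\ell}$ for $p\mid\Delta$, and $w(p^\ell)=p^{3\ell}(p^\ell,Q^*(\m))$ otherwise. Then $w(q)\leq q^4$, and
\begin{equation}\label{eq:wsum}
\sum_{q\ll P}q^{-4}w(q)\ll(P|\m|)^\ve\qquad\text{if }Q^*(\m)\neq0.
\end{equation}
When $Q^*(\m)\neq0$ we write $s(\m)$ for the square-full part of $|Q^*(\m)|$.

\begin{lemma}\label{lem:global}
Let $d,q$ be odd, with $(d,\Delta^\infty)\leq\Xi$. Then
\begin{align}
S_{d,q}(\m)&\ll\Xi^4g(\m)^2d^{3+\ve}w(q),\label{eq:U1}\\
S_{d,q}(\m)&\ll\Xi^4s(\m)d^{29/10+\ve}w(q)\qquad\text{if }Q^*(\m)\neq0.\label{eq:U2}
\end{align}
Furthermore
\begin{equation}\label{eq:U3}
\sum_{\substack{d\leq x\\(d,\Delta g(\m))=1}}|S_{d,1}(\m)|\ll x^{7/2+\ve},
\end{equation}
and
\begin{equation}\label{eq:U4}
\sideset{}{^\sharp}\sum_{d\leq D}|S_{d,q}(\m)|\ll\Xi^4g(\m)^2w(q)(Dq|\m|)^\ve\times
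\begin{cases}D^3,&\text{if }G(\m)\neq0,\\ D^{7/2},&\text{if }G(\m)=0.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds follow on multiplying together \eqref{eq:d=1} and the estimates of Lemmas \ref{lem:mixed} and \ref{lem:pure}. For \eqref{eq:U2}, note that $2v\leq v_p(Q^*(\m))$, and that $\ell\leq v_p(Q^*(\m))$ in any non-zero factor with $p\nmid\Delta$ and $r,\ell\geq1$.

For \eqref{eq:U3}, write $d=d'd''$ with $d'$ square-free, $d''$ square-full and $(d',d'')=1$. Lemma \ref{lem:pure} gives $S_{d,1}(\m)\ll d^{5/2+\ve}d''^{1/2}$, and we sum first over $d'$ and then over $d''$.

For \eqref{eq:U4}, put $N=q\Delta G(\m)$ if $G(\m)\neq0$, and $N=q\Delta g(\m)$ otherwise. Write $d=d_1d_2$ with $d_1=(d,N^\infty)$, so that $S_{d,q}=S_{d_1,q}S_{d_2,1}$. We apply \eqref{eq:U1} and \eqref{eq:rankin} to $d_1$. For the sum over $d_2$ we use \eqref{eq:U3} if $G(\m)=0$. Otherwise we use \cite[Lemma 23]{BM}, which states that the sum of $|S_{d_2,1}(\m)|$ over $d_2\leq x$ coprime to $\Delta G(\m)$ is $O(x^{3+\ve})$.
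\end{proof}

\section{Analysis of $\lambda_\m(d)$}

For $H(\m)\neq0$ we define
$$
\lambda_\m(d)=\begin{cases}d^{-2}S_{d,1}(\m),&\text{if }(d,\Delta H(\m))=1,\\0,&\text{otherwise.}\end{cases}
$$
This is a real multiplicative function. By Lemma \ref{lem:pure} it is supported on square-free integers, and $\lambda_\m(p)\ll1$ uniformly in $\m$. Our aim is to show that a given bounded sequence correlates with $\lambda_\m$ for very few $\m$.

Let $\mathcal N$ be the set of positive integers $N$ with $v_p(N)\leq200$ for all $p$. For $N\in\mathcal N$ put
$$
\tilde\lambda_\m(N)=\prod_{p\mid N}\lambda_\m(p)^{v_p(N)}\ll N^\ve.
$$

\begin{lemma}\label{lem:RS}
Let $(\m,\m')$ be a good pair with $|\m|,|\m'|\leq M$. Then for $x\geq1$ we have
$$
\sum_{N\in\mathcal N}\tilde\lambda_\m(N)\tilde\lambda_{\m'}(N)\exp(-N/x)\ll x^{1/2+\ve}M^{190+\ve}.
$$
\end{lemma}

\begin{proof}
Here $K=\QQ(u,u')$ is a field of degree $25$, and $L$ is a quadratic extension of it. Let $\xi$ be the associated Hecke character of $K$. It is non-trivial, so $L(s,\xi)$ is entire.

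We first bound the conductor. The discriminant of $\QQ(u)$ divides $\disc(F_\m)\ll M^{16}$, and similarly for $\QQ(u')$. Hence $K$ has discriminant $O(M^{160})$. With $a=F_\m(1,0)$, the number $f(au,a)=a^6f(u,1)$ is an algebraic integer, and its norm from $\QQ(u)$ is
$$
\pm a^{24}\Res(F_\m,f)\ll M^{48+12}.
$$
The same holds for $u'$. So $L=K(\sqrt\gamma)$ for an integer $\gamma\in K$ of norm $O(M^{600})$, and the conductor of $\xi$ divides $4\gamma$. Altogether $L(s,\xi)$ has conductor $O(M^{760})$. The convexity bound \cite[Chapter 5]{IK} gives
$$
L(s,\xi)\ll M^{190+\ve}|s|^7\qquad(\Re s\geq\tfrac12).
$$

Let $p\nmid\Delta H(\m)H(\m')$. Then $\ZZ_p[u,u']$ is \'etale over $\ZZ_p$, and $f(u,1)f(u',1)$ is a unit in it. The prime ideals $\mathfrak p$ of norm $p$ therefore correspond to pairs $(u_0,u_0')$ of roots of $F_\m$ and $F_{\m'}$ modulo $p$, and
$$
\xi(\mathfrak p)=\Big(\frac{f(u_0,1)f(u_0',1)}p\Big).
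$$
It follows from Lemma \ref{lem:pure} that
$$
\lambda_\m(p)\lambda_{\m'}(p)=\sum_{\mathrm N\mathfrak p=p}\xi(\mathfrak p)+O(p^{-1/2}).
$$
At all other primes the left hand side is zero. Comparing Euler products, we deduce that
$$
\sum_{N\in\mathcal N}\frac{\tilde\lambda_\m(N)\tilde\lambda_{\m'}(N)}{N^s}=L(s,\xi)E(s),
$$
where $E(s)$ is holomorphic and $O(M^\ve)$ for $\Re s\geq\frac12+\ve$. To finish, we integrate against $\Gamma(s)x^s$ along $\Re s=2$ and move the contour to $\Re s=\frac12+\ve$.
\end{proof}

\begin{lemma}\label{lem:large}
Let $D^{1-10\theta}\leq D'\leq D$ and $1\leq M\leq D^{0.51}$. Let $\beta_d$ be complex numbers with $|\beta_d|\leq1$. Then the set $\mathcal R$ of $\m$ such that $|\m|\leq M$, $H(\m)\neq0$ and
$$
\Big|\sum_{d\leq D'}\beta_d\lambda_\m(d)\Big|>D'D^{-\theta}
$$
satisfies $\#\mathcal R\ll M^{23/4}D^{200\theta+\ve}$.
\end{lemma}

\begin{proof}
We may suppose that $D$ is large and that $\beta_d$ is supported on square-free $d$. Put $x=D'^{200}$, so that $D^{199}\leq x\leq D^{200}$. Then
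$$
\Big(\sum_{d\leq D'}\beta_d\lambda_\m(d)\Big)^{200}=\sum_{N\in\mathcal N,\ N\leq x}\gamma_N\tilde\lambda_\m(N),
$$
with coefficients $\gamma_N\ll N^\ve$ that do not depend on $\m$. For suitable $z_\m$ of modulus $1$, it follows that
$$
xD^{-200\theta}\#\mathcal R\leq\sum_{N\in\mathcal N,\ N\leq x}|\gamma_N|\,\Big|\sum_{\m\in\mathcal R}z_\m\tilde\lambda_\m(N)\Big|.
$$
We apply Cauchy's inequality, insert the weight $\exp(-N/x)$, extend the sum to all of $\mathcal N$ and expand the square. Good pairs are handled by Lemma \ref{lem:RS}. The others are counted by Lemma \ref{lem:hilbert} and estimated trivially. This gives
$$
x^2D^{-400\theta}(\#\mathcal R)^2\ll xD^\ve\big(xM^{23/2}+x^{1/2}M^{190}(\#\mathcal R)^2\big).
$$
Now $M^{190}D^{400\theta}\leq D^{97.1}$, whereas $x^{1/2}\geq D^{99.5}$. The second term on the right can therefore be absorbed on the left, and the lemma follows.
\end{proof}

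\section{Proof of the theorems: initial steps}

We fix an admissible family and treat the two sums on the right of \eqref{eq:split} in turn.

\subsection{Frequencies off the dual quadric}

\begin{lemma}\label{lem:U}
For $1\leq D\leq P^{3/2}$ we have
$$
\sideset{}{^\sharp}\sum_{d\sim D}|U_d(P)|\ll\Xi^4P^{2+\ve}D^{2-\eta}.
$$
\end{lemma}

\begin{proof}
Write the left hand side as $\sum_d\alpha_dU_d(P)$, where $|\alpha_d|\leq1$ and $\alpha_d$ is supported on the range of summation. We remove the factor $d^{-5}I_{d,q}(\m;P)$ by partial summation in $d$, using Lemma \ref{lem:I}. We then remove the power of $2$ from $q$, using \eqref{eq:two}. Partial summation leaves an average over a cut-off $d\leq x$, which we take outside the sums over $\m$ and $q$. We choose the worst $x$ and absorb the cut-off into $\alpha_d$. In this way the sum is
$$
\ll P^{2+\ve}D^{-3}\sum_{Q^*(\m)\neq0}\omega(\m)\Sigma(\m),\qquad\text{where }\Sigma(\m)=\sum_{\substack{q\ll P\\2\nmid q}}\frac1{q^4}\Big|\sum_d\alpha_dS_{d,q}(\m)\Big|.
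$$
The coefficients $\alpha_d$ are independent of $\m$ and $q$. It remains to prove that
\begin{equation}\label{eq:goal}
\sum_{Q^*(\m)\neq0}\omega(\m)\Sigma(\m)\ll\Xi^4P^\ve D^{5-\eta}.
\end{equation}

By \eqref{eq:U4}, \eqref{eq:wsum}, Lemma \ref{lem:count}(2) and \eqref{eq:cone}, the vectors with $G(\m)=0$ contribute $O(\Xi^4P^\ve D^{9/2})$. For the others we have
\begin{equation}\label{eq:crude}
\Sigma(\m)\ll\Xi^4(P|\m|)^\ve g(\m)^2D^3.
\end{equation}
The decay of $\omega$ now allows us to assume that $|\m|\leq M=D^{1/2+\ve}$.

For $H(\m)\neq0$ and positive integers $l,k$, define
$$
\Lambda_\m(l,k)=\sum_{\substack{d\leq D/l\\ k\mid d}}\alpha_{ld}\Big(\frac{ld}D\Big)^2\lambda_\m(d).
$$
Trivially $\Lambda_\m(l,k)\ll D^{1+\ve}/(lk)$. Call one of the remaining vectors $\m$ \emph{exceptional} if any of the following holds:
\begin{enumerate}
\item $H(\m)=0$;
\item $s(\m)>D^{4\eta}$;
\item $|\Lambda_\m(l,k)|>D^{1-\theta}/l$ for some $l\leq D^{10\theta}$ and $k\leq D^\theta$.
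\end{enumerate}
The first case accounts for $O(M^5)$ vectors. There are $O(M^2D^{-2\eta})$ non-zero integers $t\ll M^2$ whose square-full part exceeds $D^{4\eta}$. So the second case accounts for $O(M^{6+\ve}D^{-2\eta})$ vectors, by Lemma \ref{lem:count}(1). For the third we apply Lemma \ref{lem:large} to each pair $l,k$, with $D'=D/l$, and get $O(M^{23/4}D^{211\theta+\ve})$ vectors. Since $\frac18-211\theta>2\eta$, the set $\mathcal E$ of exceptional vectors satisfies
$$
\#\mathcal E\ll D^{3-2\eta+\ve}.
$$
Arguing as in \eqref{eq:cone0}, we have $\sum_{0<|\m|\leq M}g(\m)^4|\m|^{-4}\ll M^2$. Hence Cauchy's inequality gives
$$
\sum_{\m\in\mathcal E}\frac{g(\m)^2}{|\m|^2}\ll(\#\mathcal E)^{1/2}M\ll D^{2-\eta+\ve}.
$$
In view of \eqref{eq:crude}, the contribution of $\mathcal E$ to \eqref{eq:goal} is acceptable.

Suppose finally that $\m$ is not exceptional. Write the modulus in $\Sigma(\m)$ as $ld$, where $l\mid(\Delta H(\m))^\infty$ and $(d,\Delta H(\m))=1$. By Lemma \ref{lem:pure}, the sum $S_{ld,q}(\m)$ vanishes unless $(d,q)=1$, in which case it equals $S_{l,q}(\m)d^2\lambda_\m(d)$. M\"obius inversion therefore yields
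$$
\sum_d\alpha_dS_{d,q}(\m)=\sideset{}{^\sharp}\sum_{\substack{l\leq D\\ l\mid(\Delta H(\m))^\infty}}S_{l,q}(\m)\frac{D^2}{l^2}\sum_{k\mid q}\mu(k)\Lambda_\m(l,k).
$$
By \eqref{eq:U2}, each term is
$$
\ll\Xi^4w(q)D^{2+4\eta+\ve}\,l^{9/10}|\Lambda_\m(l,k)|.
$$
We claim that $l^{9/10}\Lambda_\m(l,k)\ll D^{1-\theta+\ve}$. If $l>D^{10\theta}$ or $k>D^\theta$, this follows from the trivial bound. Otherwise it holds because $\m$ is not exceptional.

There are $O(P^\ve)$ pairs $l,k$, by \eqref{eq:rankin}. Summing over $q$ by \eqref{eq:wsum}, we find that
$$
\Sigma(\m)\ll\Xi^4P^\ve D^{3+4\eta-\theta}=\Xi^4P^\ve D^{3-\eta}.
$$
Since $\sum_{\m\neq\0}\omega(\m)\ll D^2$, this establishes \eqref{eq:goal}.
\end{proof}

\subsection{Frequencies on the dual quadric}

Here we show that $P^{-3}Y_d(P)$ is nearly independent of $P$. The weights $W_d$ are the same at both scales.

\begin{lemma}\label{lem:Y}
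For $1\leq D\leq B^{11/10}$ and $1\leq R\leq B^{1/10}$ we have
$$
\sideset{}{^\sharp}\sum_{d\sim D}\big|Y_d(B)-R^3Y_d(B/R)\big|\ll\Xi^4RB^{2+\ve}D^{13/8}.
$$
\end{lemma}

\begin{proof}
Fix $d$, and fix $\m\neq\0$ with $Q^*(\m)=0$. Put
$$
a_q=q^{-4}T_{d,q}(\m),\qquad\rho_d(\m)=\sup_q|a_q|,\qquad\Phi(y)=y^{-2}I_{d,y}(\m;B).
$$
By definition $I_{d,q}(\m;B/R)=I_{d,Rq}(\m;B)$. So the contribution of $\m$ to $Y_d(B)-R^3Y_d(B/R)$ is
\begin{equation}\label{eq:diff}
\frac{B^4}{4^6d^5}\Big(\sum_qa_q\Phi(q)-R\sum_qa_q\Phi(Rq)\Big).
\end{equation}

Write $q=q_1q_2$ with $q_1=(q,(d\Delta)^\infty)$. By \eqref{eq:two} and \eqref{eq:d=1} we have $a_q=a_{q_1}\psi(q_2)\varphi(q_2)/q_2$. On integers coprime to $\Delta$, the function $\psi$ is a Dirichlet character to a fixed modulus, possibly principal. Using $\varphi(q_2)/q_2=\sum_{j\mid q_2}\mu(j)/j$, we get
$$
\sum_{\substack{q_2\leq y\\(q_2,d\Delta)=1}}\psi(q_2)\frac{\varphi(q_2)}{q_2}=\kappa_dy+O((dy)^\ve),
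$$
with $0\leq\kappa_d\leq1$. This is trivially true for $0<y<1$ as well. Since $\sum_{q_1\mid(d\Delta)^\infty}q_1^{-\ve}\ll d^\ve$, it follows that
$$
\sum_{q\leq y}a_q=\kappa y+O\big(\rho_d(\m)(dy)^\ve\big)\qquad(y>0),
$$
for some $\kappa=\kappa(d,\m)$.

The function $\Phi$ is supported on $y\ll B$, and Lemma \ref{lem:I} gives
$$
|\Phi(y)|+y|\Phi'(y)|\ll D^2B^{-2}\omega(\m).
$$
By partial summation, each of the two terms inside the brackets in \eqref{eq:diff} equals
$$
\kappa\int_0^\infty\Phi(y)\dd y+O\big(RB^{-2+\ve}D^2\omega(\m)\rho_d(\m)\big).
$$
The main terms cancel, and so the sum in the lemma is
\begin{equation}\label{eq:Ysum}
\ll RB^{2+\ve}D^{-3}\sum_{\substack{\m\neq\0\\Q^*(\m)=0}}\omega(\m)\sideset{}{^\sharp}\sum_{d\sim D}\rho_d(\m).
\end{equation}

Suppose first that $Q^\dagger(\m)\neq0$, and note that $g(\m)\mid Q^\dagger(\m)$. Write $d=d_1d_2$ with $d_1=(d,(\Delta Q^\dagger(\m))^\infty)$. By Lemma \ref{lem:mixed} we have $a_q=0$ unless $(q,d_2)=1$. Hence \eqref{eq:two} and \eqref{eq:U1} give
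$$
\rho_d(\m)\ll\Xi^4g(\m)^2d_1^{3+\ve}|S_{d_2,1}(\m)|.
$$
By \eqref{eq:U3} and \eqref{eq:rankin}, the sum over $d$ in \eqref{eq:Ysum} is $O(\Xi^4g(\m)^2|\m|^\ve D^{7/2+\ve})$. Applying \eqref{eq:cone} with $k=4$, we see that these $\m$ contribute $O(\Xi^4RB^{2+\ve}D^{3/2})$.

If $Q^\dagger(\m)=0$, then \eqref{eq:U1} alone bounds the sum over $d$ by $O(\Xi^4g(\m)^2D^{4+\ve})$. This time Lemma \ref{lem:count}(3) lets us take $k=13/4$ in \eqref{eq:cone}, and the contribution is $O(\Xi^4RB^{2+\ve}D^{13/8})$.
\end{proof}

\section{Proof of the theorems: conclusion}

We may assume that $B$ is large. We now choose
$$
R=B^{2\delta},\qquad\Xi=B^{12\delta}.
$$

\begin{lemma}\label{lem:key}
For any admissible family we have
$$
\sideset{}{^\sharp}\sum_{d\leq B^{1+\delta}}|N_d(B)-Z_d(B)|\ll B^{4-2\delta+\ve}.
$$
\end{lemma}

\begin{proof}
It suffices to treat a range $d\sim D$ with $1\leq D\leq B^{1+\delta}$. Put $P=B/R$, so that $D\leq P^{3/2}$, and write $E_d=N_d-Z_d$. Applying \eqref{eq:split} at both scales gives
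$$
E_d(B)=R^3E_d(P)+U_d(B)-R^3U_d(P)+\big(Y_d(B)-R^3Y_d(P)\big)+O(B^{-A}).
$$

We bound the first term trivially. By Lemma \ref{lem:count}(1) the form $Q_2$ has $O(P^{4+\ve})$ zeros $\x\ll P$. Each of them is counted in $N_d(P)$ for $O(P^\ve)$ values of $d$, since $d$ must divide the odd integer $Q_1(\x)$. Also $Z_d(P)\ll P^4d^{-1+\ve}$, by \eqref{eq:T0} and Lemma \ref{lem:I}. Hence
$$
R^3\sideset{}{^\sharp}\sum_{d\sim D}|E_d(P)|\ll R^3P^{4+\ve}\ll R^{-1}B^{4+\ve}.
$$
By Lemmas \ref{lem:U} and \ref{lem:Y}, the other terms contribute
$$
\ll\Xi^4RB^{2+\ve}D^{2-\eta}\ll B^{4+52\delta-\eta+\ve}.
$$
This is satisfactory, since $\eta=100\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
We use the decomposition of $S(B)$ in Lemma \ref{lem:main}, in which only $d\ll B$ occur. For each $T$, Lemma \ref{lem:flat} removes the moduli with $(d,\Delta^\infty)>\Xi$ at a cost of $O(B^{4-2\delta+\ve})$. At the same cost, Lemma \ref{lem:key} replaces $N_d^{(T)}(B)$ by $Z_d^{(T)}(B)$ for the other moduli. The second part of Lemma \ref{lem:main} now gives $S(B)=cB^4+O(B^{4-2\delta+\ve})$.
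\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Take $W_d=W$ for all $d$. By Lemma \ref{lem:flat}, \eqref{eq:series} and \eqref{eq:rankin}, the moduli with $(d,\Delta^\infty)>\Xi$ contribute $O(B^{4-2\delta+\ve})$. For the rest, Lemma \ref{lem:key} replaces $N_d(B)$ by $Z_d(B)$.

By \cite[Lemma 13]{H} and Lemma \ref{lem:I} we have
$$
I_{d,q}(\0;B)=\tau_\infty+O\big(\min\{1,q\sqrt d/B\}\big).
$$
Together with \eqref{eq:T0}, this shows that
$$
Z_d(B)=\tau_\infty\mathfrak S(d)B^4+O(B^{3+\ve}d^{-1/2}).
$$
Summed over $d\leq B^{1+\delta}$, the error is $O(B^{7/2+\delta})$, which completes the proof.
\end{proof}

\end{document}
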